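# Hermitian K-theory of fields and Milnor's K-groups

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $A$ be any field of characteristic $\neq 2$. We compute its Hermitian K-groups and higher Witt groups, up to extensions, and we determine the filtration $(F_n)$ of the Witt ring $W(A)$ defined by Karoubi in [8]. The ideal $F_{2r}$ is the image of the periodicity map ${}_{(-1)^r}W_{2r}(A)\to W(A)$. Karoubi showed that $F_n$ contains the power $I^n$ of the fundamental ideal, in general strictly, and asked for a description of this filtration.

We write $k_p$ for Milnor's group $K_p^M(A)/2$, and $M^p_j$ for the motivic cohomology group $H^p(A,\mathbf Z(p+j))$. Reduction mod. 2 gives a map $r:M^p_j\to k_p$, with image $k_p^{(j)}$. Let $I^p_{(j)}$ be the preimage of $k_p^{(j)}$ in $I^p$, and put $I^p_{(j)}=W(A)$ for $p<0$.

Our main result is that, **with integral coefficients, the slice spectral sequences of the K-theory and of the Hermitian K-theory of $A$ have no differentials after the first** (2.7 and 3.5). The resulting graded groups are listed in 3.6.

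We deduce those of the higher Witt groups (4.1). For instance, suppose that $-1$ is a sum of two squares. Then ${}_\varepsilon W_i(A)$ has graded pieces

$$k_p^{(j)},\qquad k_{p+1},\qquad k_{p+2}/k_{p+2}^{(j-1)},$$

where $j\ge0$, $j\equiv i-1+\varepsilon$ mod. 4 and $p=i-2j$. If $j=0$ occurs, one adds the groups $k_s$ for $s\ge i+3$.

Finally, for every field $A$ of characteristic $\ne2$ we prove (4.4)

$$F_n=\sum_{a\ge0}16^a\left(I^{\,n-8a}_{(4a)}+8\,I^{\,n-8a-4}_{(4a+2)}\right).$$

We build on Röndigs and Østvær [14]. They computed the slices and the first differential of Hermitian K-theory, and proved the collapse after inverting the Hopf map $\eta$. The Hermitian spectral sequence has also been computed for rings of integers [9] and, in a connective 2-completed form, for $\mathbf R$ [2]. For K-theory, Kahn proved degeneration with finite coefficients over non-exceptional fields [6], and integrally over fields containing a separably closed field [7]. Paragraphs 2.1–2.3 adapt his method. See [1] for related results on the completed motivic sphere. Our main tool for arbitrary fields, formally real ones included, is Lemma 2.5, which expresses the whole obstruction to lifting an integral class through a few elements defined over the prime field or its extension by $\sqrt{-1}$.

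## 1. Notation and known results.

**1.1.** Let $P$ be the prime field of $A$. Put $P(i)=P[T]/(T^2+1)$ and $A(i)=A\otimes P(i)$. Functors are extended additively to products of fields. Restriction and transfer for $A(i)/A$ are denoted by res and tr.

An element of $M^p_j$ has *degree* $p$ and *twist* $j$. For $\nu$ invertible, $H^p(A,\mathbf Z/\nu(p+j))$ is étale cohomology if $j\ge0$, and zero if $j<0$ [15]. For $\nu=2$ it is $\tau^jk_p$, and an integral class $x$ has reduction $\bar x=\tau^jr(x)$. We write $\delta$ for integral Bocksteins and $\rho$ for the symbol of $-1$. For $x\in k_p$,

$$Sq^1(\tau^jx)=j\rho\,\tau^{j-1}x,\qquad Sq^2(\tau^jx)=\tbinom j2\rho^2\tau^{j-1}x.\tag{1}$$

Thus $\rho\, k_p^{(j)}=0$ for $j$ odd, and $r(\delta\tau^{j+1})=\rho$ for $j$ even.

We use the following facts on number fields and finite fields [16, Ch. VI]. The group $M^2_j$ is torsion, and $M^0_j=0$ for $j>0$. For $p\ge3$, $M^p_j$ vanishes for finite and totally imaginary fields. For $\mathbf Q$ and $p\ge3$, it vanishes if $j$ is odd, and is $\mathbf Z/2$, generated by $\delta(\tau^{j+1})\rho^{p-1}$, if $j\ge0$ is even.

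**1.2.** Milnor–Witt K-theory is the fiber product $K^{MW}_p=I^p\times_{k_p}K^M_p$, and equals $W(A)$ for $p<0$ [11]. It contains $\eta$, $\rho=[-1]$ and the hyperbolic plane $h=\mathrm{tr}(1)$. We have $\eta h=0$, and $\rho=h[i]$ over $P(i)$. The kernel of $K_*^{MW}\to k_*$ is generated by $h$ and $\eta$. A tilde denotes a lift to $K^{MW}_*$.

**1.3. LEMMA.** *Let $x\in K^M_p(A)$ satisfy $\rho^b\bar x=0$, with $b=2$ or $3$. Then $\tilde x$ can be chosen so that $\rho^{b-1}\tilde x$ is a transfer from $A(i)$.*

*Proof.* In characteristic 0, the annihilator of $\rho^b$ in $k_*$ is generated in degrees $\le1$ [12, Theorem 3.3]. By the Arason–Pfister theorem, $\bar x$ therefore comes from some $w\in I^p$ with $2^bw=0$. In positive characteristic this is automatic, since $4=0$ in $W(A)$.

Put $\tilde x=(w,x)$. The element $2^{b-1}w$ is killed by 2, so it is a transfer from $I^{p+b-1}(A(i))$ [3, Theorem 40.3]. Hence $\rho^{b-1}\tilde x$ differs from a transfer by an element $(0,2y)=h\tilde y$, which is also a transfer. ∎

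**1.4.** Let $E$ be a motivic spectrum over $P$, with effective covers $f_qE$ and slices $s_qE$. We define

$$G_{c,n},\quad D^q_{c,n},\quad S^q_{c,n}$$

as the groups $[\Sigma^c\mathrm{Spec}A_+,\Sigma^{n,n}X]$ for $X=E$, $f_qE$, $s_qE$. They form an exact couple

$$D^{q+1}_{c,n}\xrightarrow{\ t\ }D^q_{c,n}\xrightarrow{\ \lambda\ }S^q_{c,n}\xrightarrow{\ \partial\ }D^{q+1}_{c-1,n},\qquad G=\mathrm{colim}\,D^q .$$

We call $\lambda w$ the *leading term* of $w$. The first differential is $d=\lambda\partial$. These maps are $K^{MW}_*$-linear and commute with étale transfers. The map $\eta:\Sigma^{1,1}E\to E$ induces $h_1:D^q_{c,n}\to D^{q+1}_{c,n-1}$, with $\eta=th_1$ and $hh_1=0$. On $S$, the ring $K^{MW}_*$ acts through $K^M_*$.

We say that $z\in S$ *lifts* if $\partial z=0$, and that $E$ *collapses* over $A$ if every cycle of $d$ lifts. In that case an element killed by a power of $t$ is killed by $t$, and the graded group of $G$ is $\ker d/\mathrm{im}\,d$.

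**1.5.** For $E=KGL$ we have $G_{c,n}=K_{n+c}(A)$ and $S^q_{c,n}=M^{n+2q-c}_{c-q}$. Moreover $D^q_{c,n}=0$ for $q>c$, and $dx=\delta Sq^2\bar x$ ([10], [14]). Bott periodicity allows us to shift $q$ at will. The degree of an element of $D$ is that of its leading term. Thus $t$ lowers degrees by 2 and $\partial$ raises them by 3. Here $h_1=0$, so $K^{MW}_*$ acts on $D$ through $K^M_*$.

After inverting $b>1$, the Adams operation $\psi^b$ is an endomorphism of $KGL$ acting on $s_q$ by $b^q$ [13]. In particular $\partial$ vanishes rationally.

**1.6.** For the Hermitian spectrum $KQ$ we have $G_{c,n}=GW^{[n]}_{n+c}(A)$. This is the group ${}_\varepsilon L_{n+c}(A)$ of [8] when $n\equiv1-\varepsilon$ mod. 4. We recall the results of [14, §§3–6].

The forgetful map $F$ and the hyperbolic map $H$ satisfy $HF=h$. They fit into the cofiber sequence
$$KGL\xrightarrow{H}KQ\xrightarrow{\eta}\Sigma^{-1,-1}KQ\xrightarrow{F}\Sigma^{1,0}KGL.$$

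An element $z\in S^q_{c,n}$ has components $z_m$ for $2m\le q$, of twist $c-2m$ and degree $n+q-c+2m$. They are classes mod. 2, except when $2m=q$, where $z_m$ is integral. The *top* component is the one with largest $m$. The differential is

$$(dz)_m=Sq^2\bar z_m+m\rho\, Sq^1\bar z_m+(m+1)\tau\bar z_{m+1}+Sq^3Sq^1\bar z_{m-1},\tag{2}$$

except that $(dz)_m=\delta Sq^2Sq^1z_{m-1}$ when $2m=q+1$. Periodicity shifts $(c,n,q,m)$ by $(4,-4,4,2)$.

On slices, $h_1$ sends $z_m$ to $\bar z_m$. For $q$ even, $F$ is the projection onto the top summand and $H$ is twice its inclusion. For $q$ odd, $F$ is $\delta$ on the top component and $H=0$. We also use that there is no nonzero map $H\mathbf Z\to\Sigma^{a,0}H\mathbf Z/2$ for $a\ne0$.

**1.7.** The spectrum $KW=KQ[\eta^{-1}]$ has $G_{c,n}=W(A)$ for $c\equiv0$ mod. 4, and $G_{c,n}=0$ otherwise. Its slices have components mod. 2 for all $m$, with differential (2). By [14], it collapses, its homology is spanned by the classes of twist 0 with $m$ even, and $D^q_{0,n}$ has image $I^{n+q}$ in $W(A)$.

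Formula (2) then gives the class in $k_{n+q}$ of an element of $D^q_{0,n}$ with leading term $z$. It is
$$e(z)=\sum_{m\ \mathrm{even}}\rho^{-2m}x_m,\qquad\text{where } z_m=\tau^{-2m}x_m.$$

By 1.5 and the cofiber sequence in 1.6, the map $D^q_{c,n}(KQ)\to D^q_{c,n}(KW)$ is bijective for $q>c$.

## 2. Algebraic K-theory.

**2.1. LEMMA.** *Let $\ell$ be a prime invertible in a field $L$, and let $N$ be a finite $\ell$-primary Galois module split by a cyclic extension. Then $H^p_{et}(L,N\otimes\mathbf Z(p))$ is generated by the transfers of products $\zeta x$, where $\zeta\in H^0(L',N)$, $x\in K^M_p(L')$, and $L'$ runs through the subextensions.*

*Proof.* Choose a map $N_0\to N$ from a permutation lattice that is onto on the invariants of every subgroup. Its kernel $N_1$ has trivial $H^1$ for every subgroup. As the group is cyclic, $N_1$ is a summand of a permutation lattice [4]. Hence $H^{p+1}_{et}(L,N_1\otimes\mathbf Z_{(\ell)}(p))=0$ by Hilbert's theorem 90 in weight $p$ [15]. So the map from $H^p_{et}(L,N_0\otimes\mathbf Z_{(\ell)}(p))$, a sum of localized Milnor groups, is onto. ∎

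**2.2.** Let $\omega\in H^0(P(i),\mathbf Z/4(1))$ be the class of $i$. The class $2\omega^j$ is defined over $P$, and so is $\omega^j$ for $j$ even.

By 1.1, the map $\lambda$ for $KGL$ over $P(i)$ is bijective in degrees $\ge1$. Let $\xi_j$ be the lift of $\delta\omega^j$. Then $2\xi_j$ lifts $\delta\tau^j$. For $j$ even, $\xi_j$ is divisible by 2, because $\mathbf Z/8(j)$ is a trivial Galois module.

**2.3. PROPOSITION.** *Let $L$ be a field containing $i$.*

*(a) For $KGL$ over $L$, we have $\partial=0$.*

*(b) If $x\in K^M_p(L)$ and $\omega^jx$ is the reduction of an integral class, then $\xi_jx=0$.*

*Proof.* We localize at a prime $\ell$. If $\ell$ is the characteristic, motivic cohomology is torsion free [5], and (a) follows from the rational case. Otherwise a transfer argument allows us to assume $\mu_\ell\subset L$. Put $\Lambda=\mathbf Q_\ell/\mathbf Z_\ell$ and $L_\infty=L(\mu_{\ell^\infty})$. The group $\Gamma=\mathrm{Gal}(L_\infty/L)$ is trivial or isomorphic to $\mathbf Z_\ell$.

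Over a finite field or a totally imaginary number field, motivic cohomology with coefficients in $\Lambda$ vanishes in degrees $\ge2$. So every $\zeta\in H^0(\Lambda(j))$ over such a field has a unique lift $\hat\zeta$ to $D(KGL_\Lambda)$. By 2.1, all classes of $S(KGL_\Lambda)$ lift, both over $L$ and over $L_\infty$.

Next, $H^p(L,\Lambda(p+j))\to H^p(L_\infty,\Lambda(p+j))$ is injective for $j\ge0$ (Tate's lemma). Indeed, if $\Gamma$ has generator $\gamma$ and is nontrivial, the kernel is the group of coinvariants of $K^M_{p-1}(L_\infty)\otimes\Lambda(j+1)$. When $\gamma^b$ fixes $x$, the operator $\gamma^b-1$ acts on the divisible group $x\otimes\Lambda(j+1)$ by a nonzero scalar. The coinvariants therefore vanish. It follows that $D(KGL_\Lambda)$ over $L$ embeds in the same group over $L_\infty$.

Over $L_\infty$, the group $H^p(\Lambda(p+j))$ is $\Lambda(j)\otimes K^M_p$, and $\zeta\otimes x\mapsto\hat\zeta x$ is a section of $\lambda$. Hence $D^q(KGL_\Lambda)$ is the direct sum, for $a\ge0$, of $t^a$ times the images of these sections. For $b>1$ prime to $\ell$, the operation $\psi^b$ acts on the $a$-th summand by $b^{q+a}$.

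A rational class $y$ has a unique lift $\hat y\in D^q\otimes\mathbf Q$ with eigenvalue $b^q$. Consider the image of $\hat y$ in $D^q(KGL_\Lambda)$. Its components with $a>0$ are additive in $y$ and killed by $b^a-1$, so they vanish. Thus this image is the value of the section on $y$ mod. $\mathbf Z$.

If $y$ is integral, this value is zero and $\hat y$ comes from an integral element. So $y$ lifts up to a torsion class. Torsion classes lift, being Bocksteins of classes with coefficients in $\Lambda$. This proves (a).

For (b), put $\zeta=\omega^j/4$ and let $y$ reduce to $\omega^jx$. Then $\hat\zeta x$ is the image of the rational element $\hat y/4$. Hence $\xi_jx=\delta(\hat\zeta x)=0$. ∎

**2.4.** We now treat together the cases $(E,\nu)=(KGL,2)$ and $(KQ,4)$. In the second case $q$ is assumed even, so that $s_qE$ always has top summand $\Sigma^{2q,q}H\mathbf Z$.

Put $E'=KGL\wedge\mathrm{Spec}P(i)_+$. Let $g:E'\to E$ be tr in the first case and $H\circ\mathrm{tr}$ in the second. On the top summand, $g\circ\mathrm{res}=\nu$. By 2.3, all elements of $g(S(E'))$ lift.

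The *basic classes* $\zeta$ of twist $j$, with their rings of definition $P_\zeta$, are the following:

- for $\nu=2$, the class $\tau^j$ over $P$;
- for $\nu=4$, the class $2\omega^j$ over $P$, and the class $\omega^j$ over $P$ ($j$ even) or over $P(i)$ ($j$ odd).

By 2.1, every class in $H^p(A,\mathbf Z/\nu(p+j))$ is a sum $\sum_\zeta\mathrm{tr}(\zeta x_\zeta)$ with $x_\zeta\in K^M_p(A\otimes P_\zeta)$. Here tr is omitted when $P_\zeta=P$. We define $\xi(\zeta)\in D^q(E')$ over $P_\zeta$ as $\xi_j$ if $\zeta=\omega^j$, and as $2\xi_j$ otherwise.

**2.5. LEMMA.** *There are elements $\epsilon(\zeta)\in D^{q+1}(E)$ over $P_\zeta$ with the following properties.*

*(a) $t\epsilon(\zeta)=\pm g\,\xi(\zeta)$.*

*(b) Let $x\in M^p_j$, placed in the top summand of $S^q$. If $x$ mod. $\nu$ equals $\sum\mathrm{tr}(\zeta x_\zeta)$, then for any lifts $\tilde x_\zeta$,*
$$\partial x=\sum\mathrm{tr}\big(\epsilon(\zeta)\tilde x_\zeta\big).$$

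*(c) Suppose $P_\zeta=P$ and $\epsilon(\zeta)=0$. Then there is $\Theta\in D^q(\mathrm{cofib}\,g)$ over $P$ with the following property. Whenever $x$ mod. $\nu$ equals $\zeta x_\zeta$, the product $\Theta\tilde x_\zeta$ comes from an element of $D^q(E)$ with leading term congruent to $x$ modulo $g(S(E'))$.*

*(d) For $KQ$, the element $\lambda\epsilon(\zeta)$ is obtained by applying (2) to the top component $\bar\zeta=\zeta$ mod. 2.*

*Proof.* Let $C$ be the cofiber of $\lambda g:f_qE'\to s_qE$, and $\bar C$ the cofiber of $s_qE'\to s_qE$. The octahedral axiom gives a cofiber sequence
$$f_q(\mathrm{cofib}\,g)\longrightarrow C\xrightarrow{\ \partial\ }\Sigma f_{q+1}E,$$
in which $\partial$ extends the boundary map of $s_qE$. Also, $C$ is the fiber product of $\bar C$ and $\Sigma f_qE'$ over $\Sigma s_qE'$.

The relation $g\circ\mathrm{res}=\nu$ gives a map $\Sigma^{2q,q}H\mathbf Z/\nu\to\bar C$. The image of $\zeta$ under this map has boundary $\mathrm{res}\,\delta\zeta=\lambda\xi(\zeta)$. It therefore lifts to a class $Z_\zeta$ in $C$ with boundary $\xi(\zeta)$. We put $\epsilon(\zeta)=\partial Z_\zeta$. The octahedron gives (a).

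For (b), put $X=\sum\mathrm{tr}(Z_\zeta\tilde x_\zeta)$. Its boundary in $D(E')$ is $\xi_jy$, where $\omega^jy$ is the reduction mod. 4 of $(4/\nu)\,\mathrm{res}\,x$. This boundary vanishes by 2.3(b), so $X$ comes from some $x'\in S^q$. The elements $x$ and $x'$ have the same image in $\bar C$. They therefore differ by an element of $g(S(E'))$, which lifts. Thus $\partial x=\partial x'=\partial X$.

For (c), take for $\Theta$ a lift of $Z_\zeta$ to $f_q(\mathrm{cofib}\,g)$ and argue in the same way.

For (d), observe that $\partial$ factors through the cofiber $C'$ of $\lambda H:f_qKGL\to s_qKQ$. This cofiber maps to the cofiber of $s_qH$, which is $s_qKQ$ with its top summand reduced mod. 2. The image of $Z_\zeta$ there is $\bar\zeta$, by the last sentence of 1.6.

We now have two maps $C'\to\Sigma s_{q+1}KQ$, namely $\lambda\partial$ and the one given by (2). They agree on $s_qKQ$, so their difference factors through $\Sigma f_qKGL$. Its value on $Z_\zeta$ is thus an additive function of $\mathrm{tr}\,\xi(\zeta)$, with values in a group of exponent 2.

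But $\mathrm{tr}\,\xi(\zeta)$ is divisible by 2. This is clear for $\zeta=2\omega^j$. For $\zeta=\omega^j$ it follows from 2.2 if $j$ is even, and from $\mathrm{tr}\circ\mathrm{res}=2$ if $j$ is odd. ∎

**2.6. LEMMA.** *Over $P$, an element of $D(KGL)$ of degree $\ge2$ is determined by its leading term.*

*Proof.* It suffices to show that elements $w$ of degree $p\ge4$ are killed by $t$, and we may assume $P=\mathbf Q$. The generator of $M^p_j$ is not a cycle if $j\equiv2$ mod. 4. If $j\equiv0$ mod. 4, it is $d(\delta(\tau^{j+3})\rho^{p-4})$. So $\lambda w$ is a boundary, and $w=\partial z+tw'$. We conclude by descending induction on $q$. ∎

**2.7. THEOREM.** *$KGL$ collapses over every field $A$ of characteristic $\ne2$. The differential on $M^p_j$ is $x\mapsto\delta(\tau^{j-1}\rho^2r(x))$ if $j\equiv2$ mod. 4, and is zero otherwise.*

*Proof.* By 2.5, $\partial x=\epsilon(\tau^j)\,x_0$, where $x_0\in K^M_p$ lifts $r(x)$. The element $\epsilon(\tau^j)$ has degree 3 and twist $j-2$. Its leading term vanishes for $j$ odd, by 1.1. For $j$ even, we take $x=\delta\tau^{j+1}$ over $P$ and use that $\rho$ is injective on $M^3_{j-2}(P)$. This gives $\lambda\epsilon(\tau^j)=\binom j2\delta(\tau^{j-1})\rho^2$. By 2.6, $\partial x=0$ unless $j\equiv2$ mod. 4.

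Let $j\equiv2$ mod. 4. The cycle $\delta\tau^{j-1}$ lifts over $P$ by 2.6; let $\mu$ be a lift. Then
$$\epsilon(\tau^j)=\mu\rho^2,\qquad \mathrm{res}\,\mu=2\xi_{j-1},\qquad 2\mu=0.$$
For the last equality, write $2\mu=tw$. The element $w$ has degree 3 and odd twist, so $w=0$ by 1.1 and 2.6.

Suppose now $dx=0$. Then $\tau^{j-1}\rho^2x_0$ is the reduction of an integral class $y$. By 2.4, we can write
$$y\bmod4=\mathrm{tr}(\omega^{j-1}a)+2\omega^{j-1}b,$$
and then $\rho^2x_0\equiv\mathrm{tr}\,a$ mod. 2.

Let $\sigma$ be the conjugation of $A(i)$. It acts by $-1$ on $\omega^{j-1}$ and on $\xi_{j-1}$. Applying 2.3(b) to $\mathrm{res}\,y$ gives $\xi_{j-1}(a-\sigma a+2b)=0$. Taking the transfer, we get $\mu\,\mathrm{tr}\,a+2\mu b=0$. Hence $\partial x=\mu\rho^2x_0=\mu\,\mathrm{tr}\,a=0$. ∎

## 3. Hermitian K-theory.

In this section $E=KQ$. By periodicity we may take $0\le q\le3$, and we then write $j$ for $c$. The *degree* of $S^q_{c,n}$ or $D^q_{c,n}$ is the degree of $z_0$ after this normalization. In general it equals $n+q-c+4\lfloor q/4\rfloor$. Congruences on $j$ are mod. 4.

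**3.1. LEMMA.** *Let $z\in S^q$, with $0\le q\le3$. After subtracting boundaries and components of twist 0, which lift, we have $z_m=0$ for all even $m<0$. If the components mod. 2 of $dz$ vanish, then $z_m=0$ for all $m<0$. In that case, writing $\bar z_0=\tau^jx$, we have*
$$\tau\bar z_1=\tbinom j2\rho^2\tau^{j-1}x,\tag{3}$$
*where $z_1=0$ if $q\le1$.*

*Proof.* Let $m<0$ be even. If $z_m$ has twist 0, it comes from $K^{MW}_*$ by periodicity and multiplication by $h_1$. Otherwise $z_m=\tau y$. Place $y$ in position $m+1$ of $S^{q-1}$, where it is a class mod. 2. Then $dy$ has component $z_m$ in position $m$ and no lower component. We remove the even components in this way, in increasing order.

If $m<0$ is now minimal with $z_m\ne0$, then $m$ is odd and $(dz)_{m-1}=\tau z_m\ne0$. Finally, (3) is the equation $(dz)_0=0$. ∎

**3.2. LEMMA.** *Over $P$ or $P(i)$, an element $w\in D$ of degree $p\ge3$ with zero image in $G(KW)$ is killed by $t$.*

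*Proof.* We first show that $z=\lambda w$ is a boundary. Apply 3.1. The components of twist 0 with $m<0$ even vanish, because $e(z)=0$. Over a finite field or $\mathbf Q(i)$, nothing remains.

Over $\mathbf Q$, the cycle $z$ is determined by $x\in\{0,\rho^p\}$. Suppose $x=\rho^p$. Then $j\not\equiv0$, again because $e(z)=0$. By (3) and 1.1, the remaining cases are these:

- $j\equiv1$ and $q\ge1$, or $j\equiv2$ and $q\ge2$. Then $z$ is the boundary of the class $\tau^{j+1}\rho^{p-2}$ in position 0. For $q=1$ we use its integral lift $\delta(\tau^{j+2})\rho^{p-3}$.
- $j\equiv3$ and $q=3$. Then $z$ is the boundary of the integral class $\delta(\tau^j)\rho^{p-1}$ in position 1.

So $w=\partial z'+tw'$, where $w'$ satisfies the same hypotheses. Iterating gives $tw=t^{N+1}w^{(N)}$. For large $N$, the groups involved are those of $KW$, where $tw^{(N)}=0$ by 1.7. ∎

Two consequences hold over $P$ and $P(i)$.

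**(U1)** Every cycle $z$ of degree $\ge0$ lifts. Indeed $\partial z=tw$, with $w$ as in the lemma.

**(U2)** An element of $D^q$ is determined by its leading term and its image in $G(KW)$, provided that its degree is $\ge2$, or that $q=3$ and its degree is $\ge0$. The image in $G(KW)$ is automatically zero when $j\not\equiv0$.

**3.3.** By (1) and (2), the following elements of degree 0 over $P$, all with $z_0=\tau^j$, are cycles:

- for $q=1$ and $j\equiv0,1$, the element with $z_0$ alone;
- for $q=2$ and $j\equiv2$, the element with $z_1=\delta(\tau^{j-1})\rho$;
- for $q=3$ and $j\equiv3$, the element with $z_1=\rho^2\tau^{j-2}$.

By (U1) they have lifts $u_{j,q}$. We put $u_{j,2}=h_1u_{j,1}$ for $j\equiv0,1$, and $u_{j,3}=h_1u_{j,2}$ for $j\not\equiv3$.

**3.4. LEMMA.** *Let $u=u_{j,1}$ with $j\equiv1$, or $u=u_{j,2}$ with $j\equiv1,2$. Every $x\in K^M_p(A)$ with $\rho^2\bar x=0$ has a lift $\tilde x$ such that $\rho^2u\tilde x=0$.*

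*Proof.* By 1.3 and the projection formula, it suffices to prove $\rho u=0$ over $P(i)$. There we have $\rho u=[i]\,HF(u)$.

If $u=u_{j,2}$ with $j\equiv2$, then $F(u)$ has leading term $\delta(\tau^{j-1})\cdot2\{i\}=0$. So $F(u)=0$ by 2.2.

If $u=u_{j,1}$, then $F(u)=2\xi_j$. Since $H$ vanishes on odd slices, $H\xi_j=tw$ with $w\in D^2$ of degree 1. The integral component of $\lambda w$ has degree 3 and vanishes, so $2\lambda w=0$. By (U2), $2[i]w=0$, and hence $\rho u=0$. Multiplying by $h_1$ gives the last case. ∎

**3.5. THEOREM.** *$KQ$ collapses over every field $A$ of characteristic $\ne2$. More precisely, $z$ lifts as soon as the components mod. 2 of $dz$ vanish.*

*Proof.* By 2.5(a), the elements $\epsilon(\zeta)$ have zero image in $G(KW)$. Their leading terms are given by 2.5(d). So (U2) yields:

- $\epsilon(2\omega^j)=0$ for $q=0$ and $q=2$;
- for $q=0$, $\epsilon(\omega^j)=\rho^2u_{j-1,1}$ if $j\equiv2$, and $\epsilon(\omega^j)=0$ otherwise;
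- for $q=2$ and $j\equiv1$, $\epsilon(\omega^j)=\mathrm{res}\,u_{j+1,3}$.

By the first of these and 2.5(b), an integral top component divisible by 2 always lifts.

Let now $z=(z_0,z_1)$ satisfy (3), with $\bar z_0=\tau^jx$. We go through the cases.

*The case $q=0$.* By 2.5(b), $\partial z=0$ unless $j\equiv2$. If $j\equiv2$, then $\rho^2x=0$ by (3). Write $z\bmod4=\omega^jx'$. Then $\partial z=\rho^2u_{j-1,1}\tilde x'$, which vanishes by 3.4.

*The case $q=1$.* If $j\equiv0,1$, then $z=\lambda(u_{j,1}\tilde x)$. If $j\equiv2,3$, then $\rho^2x=0$. The element $\tau^j\in S^1$ over $P$ satisfies $\partial\tau^j=\rho^2u_{j-1,2}$, by (2) and (U2). So $\partial z=\rho^2u_{j-1,2}\tilde x$, which vanishes by 3.4.

*The case $q=3$.* Here $z=\lambda(u_{j,3}\tilde x)$.

*The case $q=2$, $j\not\equiv3$.* Here $z-\lambda(u_{j,2}\tilde x)$ is a top component divisible by 2, so it lifts.

*The case $q=2$, $j\equiv3$.* Put $u=u_{j-1,3}$. It is a multiple of $h_1$, so $hu=0$. Moreover $\mathrm{res}\,u=\epsilon(\omega^{j-2})$ is killed by $\eta=h_1t$, by 2.5(a) and $h_1H=0$. Hence $\mathrm{res}(u)\,\tilde a$ depends only on the class of $\tilde a$ in $k_*(A(i))$.

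Write $z_1\bmod4=\mathrm{tr}(\omega^{j-2}a)+2\omega^{j-2}b$. Then
$$\partial z_1=\mathrm{tr}(\mathrm{res}(u)\,\tilde a).$$
By (3), $\mathrm{tr}\,\bar a=\rho^2x$, and therefore $\rho^3x=0$. By 1.3, we can choose $\tilde x$ with $\rho^2\tilde x=\mathrm{tr}\,\tilde a'$. By (2) and (U2), the element $\tau^j\in S^2$ over $P$ satisfies $\partial\tau^j=\rho^2u$. So
$$\partial z_0=\mathrm{tr}(\mathrm{res}(u)\,\tilde a').$$
The class $\bar a+\bar a'$ has zero transfer, so it is the restriction of some $y\in k_*(A)$. We conclude that $\partial z=\mathrm{tr}\,\mathrm{res}(u\tilde y)=hu\tilde y=0$. ∎

**3.6. COROLLARY.** *The slice filtration of $GW_i^{[n]}(A)$ is exhaustive and separated. Let $j\ge0$ run through the integers $\equiv i-n$ mod. 4. Put $p=i-2j$, $\alpha=\binom j2\rho^2$ and $\alpha'=\binom{j+1}2\rho^2$. The graded pieces are*

$$\begin{aligned}
E^0_j&=\{x\in M^p_j:\ \alpha\,r(x)=0\},\\
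E^1_j&=\{x\in k_{p+1}:\ \alpha x=0\}\,/\,\alpha'k^{(j+1)}_{p-1},\\
E^2_j&=\{(x,y)\in k_{p+2}\times M^{p+4}_{j-2}:\ r(y)=\alpha x\}\,/\,\{(\alpha'x,\ \delta Sq^2Sq^1\tau^{j+1}x):x\in k_p\},\\
E^3_j&=k_{p+3}\,/\,(\alpha'k_{p+1}+k_{p+3}^{(j-1)}),
\end{aligned}$$

*together with the groups $k_s$, $s\ge i+4$, when $j=0$ occurs.*

*Proof.* By 3.1 and 3.5, the cycles are represented by the solutions of (3) and the components of twist 0. The argument of 3.1 shows that a boundary of this shape is the boundary of an element with components $z_0,z_1$ only. For a source with $q=3$, that element must satisfy (3), so it is a cycle. For $q\le2$, formula (2) gives the denominators above.

For large $q$, the filtration is that of $KW$, by 1.7. It is thus finite or ends with the powers of $I$, whose intersection is zero by the Arason–Pfister theorem. ∎

## 4. Higher Witt groups and the filtration of $W(A)$.

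The higher Witt group ${}_\varepsilon W_i(A)$ is the cokernel of $H$ in $GW^{[n]}_i(A)$, for $n=1-\varepsilon$. Multiplication by $\eta$ identifies it with the kernel of
$$F:GW_{i-1}^{[n-1]}(A)\longrightarrow K_{i-1}(A).$$

**4.1. THEOREM.** *The graded group of this kernel is the kernel of the map induced by $F$ from the groups of 3.6 to the homology of the differential of 2.7.*

*Proof.* One inclusion is clear. Conversely, let $z\in S^q(KQ)$ be a cycle with $Fz=dx$. We must represent its class by the leading term of an element whose image in $G(KQ)$ is killed by $F$.

If $q$ is odd, then $x=Fx'$, and we replace $z$ by $z-dx'$.

If $q$ is even, the connecting map $KGL\to\Sigma^{2,1}KQ$ sends $x$ to $2x$ in a top summand, and this class lifts. So the connecting map kills $\partial x$, and $\partial x=Fw$ for some $w\in D^q(KQ)$. As $F(tw)=0$, we may replace $z$ by $z-\lambda w$.

In both cases we now have $Fz=0$, so $z=h_1z'$. Since $h_1dz'=0$, the components mod. 2 of $dz'$ vanish. By 3.5, $z'=\lambda w'$. Then $z=\lambda(h_1w')$ and $F(h_1w')=0$. ∎

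**4.2.** Suppose that $-1$ is a sum of two squares, so that $\rho^2=0$ in $k_2$. Then $\alpha=\alpha'=0$ and K-theory has no differential. The map $F$ is injective on $E^0_j$, is $x\mapsto\delta(\tau^jx)$ on $E^1_j$, is $(x,y)\mapsto y$ on $E^2_j$, and vanishes on the remaining pieces. Applying this in degree $i-1$ gives the list in the introduction.

**4.3.** In our notation, $F_n$ is the image of $G_{0,n}(KQ)\to G_{0,n}(KW)=W(A)$. For $n$ even, this holds because the periodicity element $u_{-2}$ of [8] and $\eta^2$ both generate the free $W(\mathbf Z[1/2])$-module ${}_{-1}W_{-2}(\mathbf Z[1/2])$. For $n$ odd, it follows from the even case and the cofiber sequence in 1.6.

**4.4. THEOREM.** *For every field $A$ of characteristic $\ne2$ and every $n\ge0$,*
$$F_n=\sum_{a\ge0}16^a\left(I^{\,n-8a}_{(4a)}+8\,I^{\,n-8a-4}_{(4a+2)}\right).$$
*In particular, $F_n=I^n$ for all $n$ if $-1$ is a sum of four squares.*

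*Proof.* We work with $c=0$. Clearly $I^n\subset F_n$.

For $j\ge0$ even, take $q=-j$. Put $\zeta=\omega^j$ if $j\equiv0$, and $\zeta=2\omega^j$ if $j\equiv2$. We saw in 3.5 that $\epsilon(\zeta)=0$, so 2.5(c) provides an element $\Theta_j$. As $\eta$ is zero on $E'$, the map $KQ\to KW$ extends uniquely to the cofiber of $g$. Let $w_j\in W(P)$ be the image of $\Theta_j$.

By the last sentence of 1.6, the leading term of this image is $\bar\zeta$ in position $-j/2$. So by 1.7, $w_j\in I^j$ has class $\rho^j$ if $j\equiv0$, and $w_j\in I^{j+1}$ if $j\equiv2$. Recall that $I^s(\mathbf Q)=2^s\mathbf Z$ for $s\ge3$, and that $I^2(P)=0$ if $P$ is finite. In particular, for $j\equiv0$ and $j>0$, the element $w_j$ is an odd multiple of $2^j$.

*Lower bound.* Let $w\in I^p_{(j)}$, with $p=n-2j$. Choose $y\in M^p_j$ such that $r(y)$ is the class of $w$. Put $x=y$ if $j\equiv0$, and $x=2y$ if $j\equiv2$. Then $x\bmod4=\zeta x_\zeta$, and we may take $\tilde x_\zeta=(w,x_\zeta)$. For $p<0$ we take $x=0$ and $\tilde x_\zeta=w$. By 2.5(c), $w_jw\in F_n$.

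*Upper bound.* An element of $D^q_{0,n}$ has image in $I^{n+q}$, so only $q<0$ matters. Let $z$ be its leading term. All twists $j=-2m$ are even, so (1) and (2) give $\bar z_m=0$ for $m$ odd. We remove the other components as follows.

- A component mod. 2 with $m$ even has degree $\ge n-2j+1$. Up to periodicity it is the leading term of an element $h_1^bu_{j,1}\tilde x$. The image of this element lies in $I^j(P)\,I^{n-2j+1}\subset2^jI^{n-2j}_{(j)}$.
- An integral top component is of the form $y$ (if $j\equiv0$) or $2y$ (if $j\equiv2$). By 2.5(c) it is, modulo $g(S(E'))$, the leading term of an element with image in $w_jI^{n-2j}_{(j)}$.
- Elements of $g(S(E'))$ have lifts with zero image in $W(A)$.

Subtracting these elements raises $q$. After finitely many steps we reach $q=0$. Odd factors are harmless, since $F_n\supset2^nW(A)$. So
$$F_n=I^n+\sum_{j>0\text{ even}}w_jI^{n-2j}_{(j)}.$$

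*The value of $w_j$ for $j\equiv2$.* It remains to show that $w_j\notin I^{j+2}$ when $P=\mathbf Q$. The formula just proved gives $F_{2j}(\mathbf Q)\subset I^{j+2}$, because $I^0_{(j)}(\mathbf Q)=I$.

The cofiber of $g$ maps to the cofiber $\Sigma^{-1,-1}KQ$ of $H$. This sends $\Theta_j$ to an element $u\in G_{0,2j-1}$ with image $w_j$ and with $F(u)=\pm\mathrm{tr}(2\xi_j)$. By 2.5(a) for $KGL$, the element $F(u)$ is the image of $\epsilon(\tau^j)=\mu\rho^2$ in $K_{2j-1}(\mathbf Q)$.

Now apply 2.5(c) in twist $j-2$ to the class $\delta\tau^{j-1}$, whose reduction is $\tau^{j-2}\rho$. We obtain an element $v$ whose image in $W(\mathbf Q)$ has class $\rho^{j-1}$. The leading term of $F(v)$ is $\delta\tau^{j-1}$ modulo 2. So $F(\rho^2v)=\mu\rho^2$ by 2.6.

It follows that $u-\rho^2v\in\eta\,G_{0,2j}$, so its image lies in $F_{2j}(\mathbf Q)\subset I^{j+2}$. Hence $w_j$ has class $\rho^{j+1}$ and is an odd multiple of $2^{j+1}$. This proves the formula. The last assertion follows, since $8=0$ in $W(A)$ in that case. ∎

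**4.5. Remark.** For $A=\mathbf Q$ and $n=0,1,\dots,9$, the signatures of $F_n$ are the multiples of

$$1,\ 2,\ 4,\ 8,\ 16,\ 16,\ 16,\ 16,\ 32,\ 32.$$

For $n\le7$ this agrees with [8, 2.8], where the value 16 is also given for $n=8$. The difference comes from Lemma 1.8 of [8]. In the notation used there, $u_{-4}$ has image $2z$ and $z^2=\pm4y$, so $u_{-8}=u_{-4}^2$ has image $\pm16y$ rather than $8y$.
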